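\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\hypersetup{colorlinks=true, linkcolor=black}

\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Mov}{Mov}
\numberwithin{equation}{subsection}

\newtheorem{lem}[subsection]{Lemma}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{conj}[subsection]{Conjecture}
\newtheorem{ques}[subsection]{Question}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{rem}[subsection]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}

\title[Ricci-flat metrics and positivity of the boundary]{Complete Ricci-flat K\"ahler Metrics and Positivity of the Boundary Divisor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 MSC: 32Q25, 32U40, 14J32, 14C20}

\begin{document}

\begin{abstract}
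Let $D$ be a reduced divisor on a projective manifold $X$. We prove that every K\"ahler metric on $X\setminus D$ has finite volume if and only if $D$ has numerical dimension zero, and that this happens if and only if every closed positive $(1,1)$-current on $X\setminus D$ extends to $X$. Hence $X\setminus D$ can carry a complete Ricci-flat K\"ahler metric only when $D$ supports a non-zero effective movable divisor. No condition is imposed on the metric at infinity. In particular, we confirm Guenancia's expectation that certain irreducible log Calabi--Yau pairs have no such metric.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the non-existence side of the following question, which goes back to Yau \cite{Yau-ICM}.

\begin{ques}\label{q-yau}
Let $X$ be a projective manifold and let $D\neq 0$ be a reduced divisor on $X$, for instance with $K_X+D\sim 0$. When does $X\setminus D$ carry a complete Ricci-flat K\"ahler metric?
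\end{ques}

Tian and Yau \cite{TY} constructed such a metric when $D$ is a smooth ample anticanonical divisor. Metrics also exist when $D$ is a smooth anticanonical fibre of a map to $\PP^1$ \cite{TY,HHN}, and for several singular boundaries \cite{Hein,CL}. Each of these constructions uses some positivity of $D$, and one would like to know whether positivity is needed.

Guenancia \cite[Proposition 3.4]{Gu} used the splitting theorem to give a log Calabi--Yau pair with no such metric. That argument needs a disconnected boundary. For a connected boundary he expects the following.

\begin{conj}[{\cite[Section 3.1 and Remark 3.5]{Gu}}]\label{conj-gu}
Let $n\geq 3$. Let $X$ be the blow-up of $\PP^n$ along the intersection of two general hypersurfaces of degrees $n+1$ and $n+2$, and let $D$ be the strict transform of the first one. Then $X\setminus D$ has no complete Ricci-flat K\"ahler metric.
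\end{conj}

Here $K_X+D\sim 0$, the pair is irreducible Calabi--Yau in the sense of \cite{Gu}, and $X\setminus D$ is simply connected with one end.

A complete non-compact manifold of non-negative Ricci curvature has infinite volume. So Conjecture \ref{conj-gu} leads to a more general problem.

\begin{ques}\label{q-volume}
Which smooth quasi-projective varieties carry a K\"ahler metric of infinite volume?
\end{ques}

We answer Question \ref{q-volume} completely, in terms of a notion due to Boucksom \cite{Bou} and Nakayama \cite{Nak}.

\begin{defn}\label{def-exc}
A reduced divisor $D$ on a projective manifold is \emph{exceptional} if no non-zero effective $\R$-divisor supported on $D$ has its class in the closed movable cone.
\end{defn}

This is equivalent to $\kappa_\sigma(D)=0$, that is, to $D$ having numerical dimension zero. On a surface it says that the intersection matrix of $D$ is negative definite. Our first result replaces negative definiteness in higher dimension.

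\begin{thm}\label{thm-negative}
Let $D\neq0$ be an exceptional divisor on a projective manifold $X$ of dimension $n\geq 2$. Then there is a birational morphism $\pi\colon Y\to X$ from a projective manifold such that
\begin{itemize}
\item $\pi$ is an isomorphism over $X\setminus D$,
\item $\pi^{-1}(D)=\sum E_i$ is a simple normal crossing divisor, and
\item there is $F=\sum a_iE_i$ with all $a_i>0$ and, for each $i$, a product $\Gamma_i$ of $n-2$ ample classes, with $F\cdot E_i\cdot\Gamma_i<0$.
\end{itemize}
\end{thm}

The classes $\Gamma_i$ depend on $i$, and no contraction of $\sum E_i$ is asserted. These inequalities are nevertheless enough to control currents of arbitrary growth.

\begin{thm}\label{thm-mass}
Let $\Delta=\sum E_i$ be a simple normal crossing divisor on a compact K\"ahler manifold $Y$ of dimension $n\geq2$. Assume that there is $F=\sum a_iE_i$ with all $a_i>0$ and, for each $i$, a product $\Gamma_i$ of $n-2$ K\"ahler classes, with $F\cdot E_i\cdot\Gamma_i<0$. Then every closed positive $(1,1)$-current on $Y\setminus\Delta$ has finite mass.
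\end{thm}

These two theorems and a converse construction give our main result.

\begin{thm}\label{thm-main}
Let $X$ be a projective manifold of dimension $n\geq2$, let $D\neq0$ be a reduced divisor, and put $U=X\setminus D$. The following are equivalent.
\begin{enumerate}
\item $D$ is exceptional.
\item Every closed positive $(1,1)$-current on $U$ extends to a closed positive current on $X$.
\item Every K\"ahler metric on $U$ has finite volume.
\item Every complete K\"ahler metric on $U$ has finite volume.
\end{enumerate}
\end{thm}

For Question \ref{q-yau} this means that positivity of the boundary is necessary.

\begin{thm}\label{thm-ricci}
Let $X$, $D$ and $U$ be as in Theorem \ref{thm-main}. If $U$ carries a complete K\"ahler metric of non-negative Ricci curvature, then $D$ supports a non-zero effective movable $\R$-divisor. In particular, if $K_X+D\sim0$, then $\kappa_\sigma(-K_X)\geq1$.
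\end{thm}

Together with the existence theorems of Tian and Yau, this decides Question \ref{q-yau} for the whole series of pairs to which Conjecture \ref{conj-gu} belongs.

\begin{thm}\label{thm-blowup}
Let $n\geq2$, and let $V_1,V_2\subset\PP^n$ be smooth hypersurfaces of degrees $n+1$ and $d$ meeting transversally. Let $X$ be the blow-up of $V_1\cap V_2$ and $D$ the strict transform of $V_1$. Then $X\setminus D$ carries a complete Ricci-flat K\"ahler metric if and only if $d\leq n+1$. In particular, Conjecture \ref{conj-gu} holds.
\end{thm}

Theorem \ref{thm-main} also gives a Chow theorem for open varieties.

\begin{thm}\label{thm-chow}
Let $X$, $D$ and $U$ be as in Theorem \ref{thm-main}, with $D$ exceptional. Then every closed analytic hypersurface of $U$ is algebraic, every meromorphic function on $U$ is rational, and every holomorphic function on $U$ is constant.
\end{thm}

Thus a prime divisor with Stein complement is movable. This should be compared with the work of H\"oring and Peternell \cite{HP} on the normal bundle of such a divisor. Without projectivity we have a result for smooth boundaries.

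\begin{thm}\label{thm-kahler}
Let $D$ be a smooth connected hypersurface in a compact K\"ahler manifold $X$ of dimension $n\geq2$. If $\OO_D(D)$ is not pseudo-effective, then every K\"ahler metric on $X\setminus D$ has finite volume. In particular, no complete K\"ahler metric on $X\setminus D$ has non-negative Ricci curvature.
\end{thm}

We end with some comments on earlier work and on the range of the results.

\begin{rem}\leavevmode
\begin{itemize}
\item Suppose that $D$ contracts to a point, as it does in Conjecture \ref{conj-gu}. Then $D$ is the polar set of a plurisubharmonic function on a neighbourhood, and the mass bound follows from a classical cut-off argument, see Sibony \cite{Sib}. The new point in Theorem \ref{thm-main} is that a numerical condition is enough, and that it is the exact condition.

For an example outside the classical range, blow up the flag threefold in $\PP^2\times\PP^2$ along the intersection of general divisors of bidegrees $(2,2)$ and $(1,3)$. The strict transform $D$ of the first is anticanonical with normal bundle $\OO(1,-1)$. This bundle has square $-4$ and degree zero against $\OO(1,1)$, so neither it nor its dual is pseudo-effective. Theorem \ref{thm-ricci} excludes a complete Ricci-flat K\"ahler metric on the complement.

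\item The numerical dimension in Theorem \ref{thm-ricci} cannot be replaced by the Iitaka dimension. Serre's ruled surface over an elliptic curve has a section $D$ with $D^2=0$ and $\kappa(D)=0$ whose complement is biholomorphic to $(\C^*)^2$, and so has a complete flat metric.

\item We construct no new Ricci-flat metrics, and we do not claim that the condition in Theorem \ref{thm-ricci} is sufficient. The existence side of Question \ref{q-yau} is not settled here.
\end{itemize}
\end{rem}

Section 2 fixes notation and states the results that we quote. The proofs are in Section 3.

\section{Preliminaries}

We work over $\C$. Manifolds are connected, and $n\geq 2$ denotes the dimension. An empty product of classes or forms equals $1$.

\subsection{Movable divisors}\label{ss-mov}
Let $X$ be a projective manifold. The \emph{movable cone} $\Mov(X)\subset N^1(X)_\R$ is the closed convex cone generated by the effective divisors whose linear system has no fixed component. An $\R$-divisor is \emph{movable} if its class lies in $\Mov(X)$. We use three consequences of the definition.
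\begin{itemize}
\item The sum of an ample class and a movable class is interior to $\Mov(X)$.
\item If the class of a $\Q$-divisor is interior to $\Mov(X)$, then some multiple of it has a non-empty linear system with no fixed component.
\item A movable divisor restricts to a pseudo-effective divisor on every smooth prime divisor. So a smooth prime divisor whose normal bundle is not pseudo-effective is exceptional.
\end{itemize}

\subsection{Orthogonality}
Let $L$ be a big divisor on $X$. When $|mL|\neq\emptyset$, take a resolution $\pi_m\colon Y_m\to X$ of its base ideal and write $\pi_m^*L=H_m+N_m$, where $mN_m$ is the fixed part of $|m\pi_m^*L|$ and $mH_m$ is base point free. The number $H_m^{n-1}\cdot N_m$ does not depend on the resolution. Fujita approximation and the orthogonality estimate of Boucksom, Demailly, P\u{a}un and Peternell give the following.

\begin{thm}[{\cite[Theorem 4.1]{BDPP}, \cite[Section 11.4]{Laz}}]\label{thm-orth}
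We have $\liminf_{m\to\infty}H_m^{n-1}\cdot N_m=0$.
\end{thm}

\subsection{Coverings and matrices}
The first statement is the Knaster--Kuratowski--Mazurkiewicz lemma. Its open form follows from the usual closed form by shrinking the cover.

\begin{lem}[\cite{KKM}]\label{lem-kkm}
Let $W_1,\dots,W_r$ be an open cover of the simplex $\{a\in\R^r_{\geq0}:\sum a_i=1\}$ such that $a_i>0$ on $W_i$. Then $\bigcap W_i\neq\emptyset$.
\end{lem}

The second is a standard fact about $M$-matrices.

\begin{lem}\label{lem-matrix}
Let $(m_{ij})$ be a real square matrix with $m_{ij}\geq0$ for $i\neq j$. Assume that there are $a_j>0$ with $\sum_jm_{ij}a_j<0$ for all $i$. Then for any numbers $c_j>0$ there are $b_i>0$ with $\sum_ib_im_{ij}=-c_j$ for all $j$.
\end{lem}

\begin{proof}
For large $\lambda$ we can write $(-m_{ij}a_j)=\lambda(I-Q)$, where $Q$ has non-negative entries and all its row sums are less than $1$. Take $b$ to be the row vector $\lambda^{-1}(c_ja_j)_j\sum_{k\geq0}Q^k$.
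\end{proof}

\subsection{Forms and currents}
Our general reference is \cite{Dem}. We normalise $dd^c=\frac{i}{2\pi}\partial\bar\partial$. Let $(Y,\omega)$ be a compact K\"ahler manifold and $\Delta\subset Y$ a reduced divisor. Norms are taken with respect to $\omega$ unless another metric is indicated.

A real form $\Xi$ of degree $2n-2$ defines a Hermitian form
\[
\lambda\longmapsto \frac{\Xi\wedge i\lambda\wedge\bar\lambda}{\omega^n}
\]
on $(1,0)$-covectors. It depends only on the $(n-1,n-1)$-part of $\Xi$. \emph{An inequality between forms of degree $2n-2$ always refers to these Hermitian forms.} If $\Xi\geq0$ and $T$ is a positive $(1,1)$-current, then $T\wedge\Xi$ is a positive measure.

A closed positive $(1,1)$-current $T$ on $Y\setminus\Delta$ has \emph{finite mass} if $\int_{Y\setminus\Delta}T\wedge\omega^{n-1}<\infty$. By Skoda's theorem \cite{Sko}, this holds if and only if $T$ extends to a closed positive current on $Y$. We will verify it by the following test.

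\begin{lem}\label{lem-test}
Let $V$ be a neighbourhood of $\Delta$. Let $\xi_N$, $N\geq1$, be smooth real $(2n-3)$-forms on $V\setminus\Delta$ such that
\begin{itemize}
\item each $\xi_N$ vanishes near $\Delta$,
\item the $\xi_N$ are uniformly bounded on each compact subset of $V\setminus\Delta$, and
\item $d\xi_N\geq f_N\,\omega^{n-1}$, for continuous functions $f_N\geq0$ converging pointwise to a positive constant.
\end{itemize}
Then every closed positive $(1,1)$-current $T$ on $Y\setminus\Delta$ has finite mass.
\end{lem}

\begin{proof}
Choose a smooth function $\zeta\geq0$ with compact support in $V$ and equal to $1$ near $\Delta$. The form $\zeta\xi_N$ has compact support in $Y\setminus\Delta$, so $\int T\wedge d(\zeta\xi_N)=0$. Hence
\[
\int\zeta f_N\,T\wedge\omega^{n-1}\leq-\int T\wedge d\zeta\wedge\xi_N .
\]
The support of $d\zeta$ is compact in $V\setminus\Delta$, so the right side is bounded independently of $N$. Now apply Fatou's lemma.
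\end{proof}

\subsection{Volume}
The next lemma is a case of the finiteness of non-pluripolar products on compact K\"ahler manifolds \cite{BEGZ}.

\begin{lem}\label{lem-volume}
A K\"ahler form $T$ on $Y\setminus\Delta$ of finite mass has finite volume.
\end{lem}

\begin{proof}
Extend $T$ to $Y$ and write it as $\theta+dd^cu$, where $\theta$ is smooth and $u$ is quasi-plurisubharmonic. Then $u$ is smooth off $\Delta$. Choose a K\"ahler form $\omega'\geq\theta$. The function $u_k=\max(u,-k)$ is bounded and $\omega'$-plurisubharmonic, so the Bedford--Taylor measure $(\omega'+dd^cu_k)^n$ has total mass $\int_Y\omega'^n$. This measure dominates $T^n$ on the open set $\{u>-k\}\setminus\Delta$, and these sets exhaust $Y\setminus\Delta$.
\end{proof}

\begin{thm}[Calabi, Yau \cite{Yau-vol}]\label{thm-CY}
A complete non-compact Riemannian manifold of non-negative Ricci curvature has infinite volume.
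\end{thm}

\subsection{Existence of Ricci-flat metrics}
The following is used only for the ``if'' part of Theorem \ref{thm-blowup}.

\begin{thm}[\cite{TY}, see also \cite{HHN} for (2)]\label{thm-TY}
Let $X$ be a projective manifold and $D\in|-K_X|$ a smooth connected divisor. Then $X\setminus D$ carries a complete Ricci-flat K\"ahler metric in each of the following cases.
\begin{enumerate}
\item Some $|mD|$ is base point free and embeds a neighbourhood of $D$, and no compact curve in $X\setminus D$ is homologous to a linear combination of curves in $D$.
\item $D$ is a fibre of a morphism $X\to\PP^1$.
\end{enumerate}
\end{thm}

\section{Proofs of the main theorems}

\subsection{Proof of Theorem \ref{thm-negative}}

\begin{proof}
Write $D=\sum D_l$ and fix a very ample divisor $A$ on $X$.

\medskip\noindent\emph{Step 1: the model $Y$.}
For integers $m,k\geq1$, the system $|m(A+kD)|$ contains $|mA|+mkD$. So its base locus lies in $D$, and its moving part is $|m(A+B)|$ for a $\Q$-divisor $0\leq B\leq kD$.

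The coefficients of $B$ are bounded independently of $m$ and $k$. Otherwise, divide the movable divisors $A+B$ by the largest coefficient of $B$ and pass to a limit. This gives a non-zero effective movable $\R$-divisor supported on $D$, which is excluded. So there is an integer $k_0\geq0$ with $B\leq k_0D$ in all cases.

Put $L=A+(k_0+1)D$. Every member of $|mL|$ contains $mD$. Let $\pi\colon Y\to X$ be a log resolution of $D$ and of the base ideal of $|mL|$ which is an isomorphism over $X\setminus D$. Write $\pi^{-1}(D)=\sum E_i$, and write $\pi^*L=H+N$ as in Theorem \ref{thm-orth}. Then
\[
\pi^*D\leq N\leq(k_0+1)\pi^*D .
\]
Thus $H$ is nef and $H-\pi^*A$ is an effective combination of the $E_i$. By Theorem \ref{thm-orth} we can choose $m$ so that
\begin{equation}\label{eq-small}
H^{n-1}\cdot\pi^*D\leq H^{n-1}\cdot N<\min_l A^{n-1}\cdot D_l .
\end{equation}

\medskip\noindent\emph{Step 2: every non-zero effective combination of the $E_i$ is negative on some $E_i$.}
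Let $F=\sum a_iE_i$ with $a_i\geq0$, and assume that
\begin{equation}\label{eq-nonneg}
F\cdot E_i\cdot\Gamma\geq0
\end{equation}
for all $i$ and all products $\Gamma$ of $n-2$ ample classes. By continuity this also holds for products of nef classes. We show that $F=0$.

Put $F_X=\pi_*F$. We first claim that $F\leq\pi^*F_X$. This is a form of the negativity lemma, with the usual proof. Write $F-\pi^*F_X=P-Q$, where $P$ and $Q$ are effective, $\pi$-exceptional, and have no common component. Suppose $P\neq0$ and let $k=\dim\pi(\Supp P)\leq n-2$. Take $M$ very ample on $Y$ and put
\[
\Gamma=(\pi^*A)^k\cdot M^{n-2-k}.
\]
By Bertini's theorem $\Gamma$ is the class of a smooth connected surface. By the choice of $k$,
\[
\pi^*A\cdot P\cdot\Gamma=\pi^*F_X\cdot P\cdot\Gamma=0,\qquad M\cdot P\cdot\Gamma>0 .
\]
Also $(\pi^*A)^2\cdot\Gamma>0$. The Hodge index theorem on this surface gives $P^2\cdot\Gamma<0$. Hence
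\[
F\cdot P\cdot\Gamma=P^2\cdot\Gamma-Q\cdot P\cdot\Gamma<0 .
\]
The components of $P$ are among the $E_i$, so this contradicts \eqref{eq-nonneg}. The claim follows.

Let $\mu$ be the largest coefficient of $F_X$. By the claim, $F\leq\mu\,\pi^*D$. Since $H-\pi^*A$ is an effective combination of the $E_i$, \eqref{eq-nonneg} gives
\[
F\cdot\big(H^{n-1}-(\pi^*A)^{n-1}\big)=\sum_{j=0}^{n-2}F\cdot(H-\pi^*A)\cdot H^j\cdot(\pi^*A)^{n-2-j}\geq0 .
\]
Therefore
\[
\mu\min_lA^{n-1}\cdot D_l\leq F_X\cdot A^{n-1}\leq F\cdot H^{n-1}\leq\mu\,H^{n-1}\cdot\pi^*D .
\]
By \eqref{eq-small} we get $\mu=0$, and so $F=0$.

\medskip\noindent\emph{Step 3: one combination is negative on every $E_i$.}
Let $W_i$ be the set of points $a$ of the standard simplex such that $(\sum_ja_jE_j)\cdot E_i\cdot\Gamma<0$ for some product $\Gamma$ of $n-2$ ample classes. The sets $W_i$ are open, and they cover the simplex by Step 2. Since $E_j\cdot E_i\cdot\Gamma\geq0$ for $j\neq i$, we have $a_i>0$ on $W_i$. By Lemma \ref{lem-kkm} the $W_i$ have a common point, and this point gives the required $F$.
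\end{proof}

\subsection{Proof of Theorem \ref{thm-mass}}

Near $\Delta$ we construct a positive $(n-2,n-2)$-form $G$ with logarithmic growth, and a function $\psi$ tending to $+\infty$ with $dd^c\psi\wedge G<0$. The function comes from the matrix $(E_j\cdot E_i\cdot\Gamma_i)$ and the form comes from its transpose. We then pair them by Green's formula, as in the Lelong--Jensen formulas of \cite{Sko,Sib}.

\begin{proof}
Fix a K\"ahler form $\omega$ on $Y$. Represent $\Gamma_i$ by a product $G_i$ of $n-2$ K\"ahler forms on $Y$. Let $s_i$ be the canonical section of $\OO_Y(E_i)$, and choose a Hermitian metric with curvature form $\Theta_i$ such that
\[
\tau_i:=-\log|s_i|^2\geq1 .
\]
Then $dd^c\tau_i=\Theta_i$ off $\Delta$. Put
\[
R=\sum a_i\tau_i,\qquad\Theta=\sum a_i\Theta_i,\qquad\theta_i=\frac{a_i\tau_i}{R}.
\]
So $\sum\theta_i=1$, and the sets $\{R>R_0\}\cup\Delta$ form a basis of neighbourhoods of $\Delta$. On $Y\setminus\Delta$ we also use
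\[
P=\sum\tau_i^{-3/2}\,d\tau_i\wedge d^c\tau_i\geq0,\qquad\Omega=\omega+P .
\]
The letters $c$ and $C$ denote positive constants which may change from line to line.

\medskip\noindent\emph{Step 1: the form $G$.}
The matrix $m_{ij}=E_j\cdot E_i\cdot\Gamma_i$ satisfies the hypotheses of Lemma \ref{lem-matrix}. So there are $b_i>0$ with $\sum_ib_im_{ij}=-\int_{E_j}\omega^{n-1}$ for all $j$. This says that the smooth closed form
\[
\omega^{n-1}+\sum b_i\,\Theta_i\wedge G_i
\]
has integral zero on each $E_j$. Let $V$ be a neighbourhood which deformation retracts onto $\Delta$. Then
\[
H^{2n-2}(V,\R)\cong H^{2n-2}(\Delta,\R)\cong\bigoplus_jH^{2n-2}(E_j,\R).
\]
So the above form equals $d\eta$ for a smooth real $(2n-3)$-form $\eta$ on $V$. After shrinking $V$, the form $\eta$ is bounded. Put
\[
G=\sum b_i\tau_iG_i .
\]
Since the $G_i$ are closed,
\begin{equation}\label{eq-G}
dd^cG-d\eta=-\omega^{n-1}\quad\text{on }V\setminus\Delta .
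\end{equation}
The form $G/R$ is a non-negative combination of the $G_i$ whose coefficients have sum between two positive constants. So for every $(1,1)$-form $\beta\geq0$,
\begin{equation}\label{eq-comp}
c\,\beta\wedge\omega^{n-2}\leq\beta\wedge G/R\leq C\,\beta\wedge\omega^{n-2}.
\end{equation}

\medskip\noindent\emph{Step 2: the function $\psi$.}
On $E_i$, the operator $\varphi\mapsto dd^c\varphi\wedge G_i/\omega^{n-1}$ is elliptic and self-adjoint, and its kernel consists of the constants. We have $\int_{E_i}\Theta\wedge G_i=F\cdot E_i\cdot\Gamma_i<0$. Hence there is a smooth function $\varphi_i$ on $E_i$ such that $-(\Theta+dd^c\varphi_i)\wedge G_i$ is a positive volume form on $E_i$. Extend $\varphi_i$ to a smooth function on $Y$.

Fix $C_1>0$ such that $\sum\Theta_i/(2\sqrt{\tau_i})\leq C_1\omega$ on $Y\setminus\Delta$. Then fix $\epsilon>0$ so small that the forms
\[
\alpha_i=-(\Theta+dd^c\varphi_i)-2C_1\epsilon\,\omega
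\]
still satisfy
\begin{equation}\label{eq-tangent}
(\alpha_i\wedge G_i)|_{E_i}>0 .
\end{equation}
Define
\[
\psi=R+\epsilon\sum\sqrt{\tau_i}+\sum\theta_i\varphi_i,\qquad\alpha=\sum\theta_i\alpha_i .
\]
The function $\psi$ tends to $+\infty$ along $\Delta$, and the form $\alpha$ is bounded.

We estimate $dd^c\psi$. By the definition of $\Omega$ we have $|d\tau_j|_\Omega\leq CR^{3/4}$. As a function of the $\tau_j$, each $\theta_i$ has first derivatives $O(R^{-1})$ and second derivatives $O(R^{-2})$. Thus $|d\theta_i|_\Omega\leq CR^{-1/4}$ and $|dd^c\theta_i|_\Omega\leq CR^{-1/2}$. It follows that
\[
\big|dd^c(\theta_i\varphi_i)-\theta_i\,dd^c\varphi_i\big|_\Omega\leq CR^{-1/4}.
\]
We also have
\[
dd^c\sum\sqrt{\tau_i}=\sum\frac{\Theta_i}{2\sqrt{\tau_i}}-\frac14P\leq C_1\omega-\frac14P .
\]
Combining these, for $R$ large we get
\begin{equation}\label{eq-hess}
-dd^c\psi\geq\alpha+C_1\epsilon\,\omega+\frac\epsilon4P-CR^{-1/4}\,\Omega\geq\alpha+\frac\epsilon8P .
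\end{equation}

\medskip\noindent\emph{Step 3: after shrinking $V$, we have}
\begin{equation}\label{eq-key}
-dd^c\psi\wedge G\geq cR\;\Omega\wedge\omega^{n-2}\quad\text{on }V\setminus\Delta .
\end{equation}
By \eqref{eq-comp} and \eqref{eq-hess}, it is enough to show that
\begin{equation}\label{eq-local}
\Big(\alpha+\frac\epsilon{16}P\Big)\wedge\frac GR\geq c\,\omega^{n-1}
\end{equation}
near $\Delta$. By compactness we may work near one point $y\in\Delta$.

For each $E_j$ through $y$, let $z_j$ be a local equation. Then $\partial\tau_j=-dz_j/z_j+O(1)$. As we approach $y$, we have $\tau_j^{-3/2}|z_j|^{-2}\to\infty$ and $\tau_j^{-3/2}\to0$. So for any $K,\delta>0$ there is a neighbourhood of $y$ on which
\begin{equation}\label{eq-P}
\frac\epsilon{16}P\geq K\sum_{E_j\ni y}i\,dz_j\wedge d\bar z_j-\delta\,\omega .
\end{equation}
By \eqref{eq-comp}, the Hermitian form attached to $i\,dz_j\wedge d\bar z_j\wedge G/R$ is at least $c\,|dz_j\wedge\lambda|^2$. There are two cases.

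\begin{enumerate}
\item \emph{The point $y$ lies on two different components $E_j$ and $E_k$.} Then $dz_j$ and $dz_k$ are independent, so $|dz_j\wedge\lambda|^2+|dz_k\wedge\lambda|^2\geq c\,|\lambda|^2$ near $y$. The form $(\alpha-\omega)\wedge G/R$ is bounded. So \eqref{eq-local} follows from \eqref{eq-P} with $\delta=1$ and $K$ large.

\item \emph{The point $y$ lies on $E_j$ only.} As we approach $y$, we have $\theta_j\to1$. Hence $\alpha\to\alpha_j(y)$ and $G/R\to(b_j/a_j)G_j(y)$. At $y$, the Hermitian form attached to $i\,dz_j\wedge d\bar z_j\wedge G_j$ is semi-positive, and its kernel is the line spanned by $dz_j$. By \eqref{eq-tangent}, the form attached to $\alpha_j\wedge G_j$ is positive on this line. Therefore
\[
(\alpha_j+K\,i\,dz_j\wedge d\bar z_j-\delta\,\omega)\wedge G_j
\]
is positive definite at $y$ for $K$ large and $\delta$ small. Now \eqref{eq-local} follows from \eqref{eq-P} and the two limits above.
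\end{enumerate}
This proves \eqref{eq-key}.

\medskip\noindent\emph{Step 4: the error term.}
The form $d\psi$ is a combination of the $d\tau_i$ with bounded coefficients, plus a bounded form. Since $\eta$ is bounded, for every $(1,0)$-covector $\lambda$ we get
\begin{align*}
\left|\frac{d\psi\wedge\eta\wedge i\lambda\wedge\bar\lambda}{\omega^n}\right|
&\leq C\,|\lambda|\Big(|\lambda|+\sum|\partial\tau_i\wedge\lambda|\Big)\\
&\leq CR^{3/4}\Big(|\lambda|^2+\sum\tau_i^{-3/2}|\partial\tau_i\wedge\lambda|^2\Big).
\end{align*}
The second line uses $xy\leq\tau^{3/4}(x^2+\tau^{-3/2}y^2)$. The last bracket is comparable to the Hermitian form attached to $\Omega\wedge\omega^{n-2}$. Hence
\[
d\psi\wedge\eta\leq CR^{3/4}\,\Omega\wedge\omega^{n-2}.
\]
Compare this with \eqref{eq-key}. After shrinking $V$ once more, we have $\psi>0$ and
\begin{equation}\label{eq-sign}
dd^c\psi\wedge G+d\psi\wedge\eta\leq0\quad\text{on }V\setminus\Delta .
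\end{equation}

\medskip\noindent\emph{Step 5: the test forms.}
Let $\chi$ be a smooth convex non-increasing function on $[0,\infty)$ with $\chi(0)=1$ and $\chi=0$ on $[1,\infty)$. For $N\geq1$ put
\[
f=f_N=\chi(\psi/N),\qquad\xi_N=d^cf\wedge G-f\,(d^cG-\eta).
\]
By \eqref{eq-G},
\[
d\xi_N=f\,\omega^{n-1}+dd^cf\wedge G+df\wedge\eta-\sum b_i\,(d^cf\wedge d\tau_i+df\wedge d^c\tau_i)\wedge G_i .
\]
Each bracket in the last sum has type $(2,0)+(0,2)$, so that sum has no $(n-1,n-1)$-part. The two middle terms add up to
\[
\frac{\chi''(\psi/N)}{N^2}\,d\psi\wedge d^c\psi\wedge G+\frac{\chi'(\psi/N)}{N}\,\big(dd^c\psi\wedge G+d\psi\wedge\eta\big).
\]
This is non-negative by \eqref{eq-sign}, because $\chi''\geq0$ and $\chi'\leq0$. Hence $d\xi_N\geq f_N\,\omega^{n-1}$.

The form $\xi_N$ vanishes where $\psi>N$. On compact subsets of $V\setminus\Delta$ we have $f_N\to1$ in $C^1$, so the $\xi_N$ are uniformly bounded there. Lemma \ref{lem-test} finishes the proof.
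\end{proof}

\subsection{Proof of Theorem \ref{thm-kahler}}

\begin{proof}
Fix a K\"ahler form $\omega$ on $X$. By Lamari's criterion \cite[Lemme 3.3]{Lam}, a line bundle on $D$ is pseudo-effective if and only if it has non-negative degree against every strictly positive $dd^c$-closed $(n-2,n-2)$-form. So there is such a form $g$ with $\int_Dc_1(\OO_D(D))\wedge g<0$. Choose $\delta>0$ so that this inequality also holds for $g_\delta=g+\delta\,\omega^{n-2}|_D$.

By Hodge theory on the K\"ahler manifold $D$, we can write $g=h+\partial a+\bar\partial\bar a$ with $h$ real and closed. So $g$ is the $(n-2,n-2)$-part of the closed real form $\tilde g=h+d(a+\bar a)$. Let $r\colon V\to D$ be the retraction of a tubular neighbourhood defined by $\omega$. Its differential is complex linear at the points of $D$. Put
\[
G=r^*\tilde g+\delta\,\omega^{n-2}.
\]
This form is closed. At the points of $D$ its $(n-2,n-2)$-part is $r^*g+\delta\,\omega^{n-2}$. So after shrinking $V$,
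\begin{equation}\label{eq-weak}
G\wedge i\lambda\wedge\bar\lambda\wedge i\mu\wedge\bar\mu\geq c\,|\lambda\wedge\mu|^2\,\omega^n
\end{equation}
for all $(1,0)$-covectors $\lambda,\mu$.

On $D$, the operator $\varphi\mapsto dd^c\varphi\wedge g_\delta$ is elliptic of index zero, and its kernel consists of the constants. Since $dd^cg_\delta=0$, its image is the space of top-degree forms of integral zero. Hence $\OO_X(D)$ has a Hermitian metric whose curvature $\Theta$ satisfies $-(\Theta\wedge G)|_D>0$. Let $s$ be the canonical section and put
\[
\rho=\log|s|^2+K|s|^2 .
\]
Off $D$ we have $dd^c\rho=-\Theta+K\,dd^c|s|^2$. At a point of $D=\{z=0\}$, the form $dd^c|s|^2$ is a positive multiple of $i\,dz\wedge d\bar z$. We argue as in case (2) of Step 3 in the proof of Theorem \ref{thm-mass}, using \eqref{eq-weak}. For $K$ large and $V$ small this gives
\[
dd^c\rho\wedge G\geq c\,\omega^{n-1}\quad\text{on }V\setminus D .
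\]

Let $\gamma$ be a smooth non-decreasing function on $\R$, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. Put $\xi_N=\gamma(\rho+N)\,d^c\rho\wedge G$. Then
\[
d\xi_N=\gamma'(\rho+N)\,d\rho\wedge d^c\rho\wedge G+\gamma(\rho+N)\,dd^c\rho\wedge G\geq c\,\gamma(\rho+N)\,\omega^{n-1}.
\]
So Lemma \ref{lem-test} applies. The theorem follows from Lemma \ref{lem-volume} and Theorem \ref{thm-CY}.
\end{proof}

\subsection{Proof of the main result (Theorem \ref{thm-main})}

\begin{proof}
Fix a very ample divisor $A$ on $X$, and a Hermitian metric on $\OO_X(A)$ whose curvature $\omega$ is a K\"ahler form.

$(1)\Rightarrow(2)$. Take $\pi\colon Y\to X$ as in Theorem \ref{thm-negative}. By Theorem \ref{thm-mass}, a closed positive $(1,1)$-current on $U$ has finite mass with respect to every K\"ahler form on $Y$. Some K\"ahler form on $Y$ dominates $\pi^*\omega$. So the current has finite mass on $X$, and it extends.

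$(2)\Rightarrow(3)$ is Lemma \ref{lem-volume}, and $(3)\Rightarrow(4)$ is trivial.

$(4)\Rightarrow(1)$. Assume that $B\neq0$ is an effective movable $\R$-divisor supported on $D$. We construct a complete K\"ahler metric of infinite volume. Let $K_1\subset K_2\subset\cdots$ be compact sets whose interiors exhaust $U$.

For each $j$, choose a $\Q$-divisor $B_j\geq4^jB$ supported on $D$ such that $A+B_j$ is interior to $\Mov(X)$. Choose $m$ such that $mB_j$ is integral and $|m(A+B_j)|$ has no fixed component. View a basis $\sigma_1,\dots,\sigma_r$ of $H^0(X,m(A+B_j))$ as sections of $\OO_X(mA)$ over $U$, and put
\[
u_j=\frac1m\log\sum|\sigma_l|^2 .
\]
The span of the $\sigma_l$ contains $H^0(X,mA)$. So $u_j$ is smooth and bounded below on $U$, and $\omega+dd^cu_j\geq0$. Let $\chi_j$ be a smooth convex function on $\R$ which is constant on $(-\infty,1+\max_{K_j}u_j]$ and has slope $1$ near $+\infty$. Then
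\[
\omega_j=\omega+dd^c\chi_j(u_j)
\]
is smooth, closed and semi-positive on $U$, and it equals $\omega$ on $K_j$.

The function $\chi_j(u_j)-u_j$ is bounded. So $\omega_j$ is the curvature on $U$ of a metric on $A+B_j$ whose local weights differ by bounded functions from those of the linear system $|m(A+B_j)|$. These weights are locally bounded above, so they extend plurisubharmonically across $D$. They are locally bounded outside a set of codimension at least two, so the curvature current puts no mass on $D$. Therefore
\[
\int_U\omega_j\wedge\omega^{n-1}=(A+B_j)\cdot A^{n-1}\geq4^j\,B\cdot A^{n-1}.
\]

On each compact subset of $U$, all but finitely many $\omega_j$ equal $\omega$. So $T=\sum_j2^{-j}\omega_j$ is a smooth closed semi-positive form on $U$, and it has infinite mass. Let $\omega_0$ be any complete K\"ahler form on $U$, for example one of Poincar\'e type on a log resolution. Then $\omega_0+\omega+T$ is a complete K\"ahler form, and
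\[
\int_U(\omega_0+\omega+T)^n\geq\int_UT\wedge\omega^{n-1}=\infty .\qedhere
\]
\end{proof}

The three remaining theorems are now short consequences.

\begin{proof}[Proof of Theorem \ref{thm-ricci}]
The manifold $U$ is not compact, so the metric has infinite volume by Theorem \ref{thm-CY}. By Theorem \ref{thm-main}, $D$ is not exceptional. Equivalently, $\kappa_\sigma(D)\geq1$ \cite{Bou,Nak}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-blowup}]
Let $h$ be the pullback of the hyperplane class and $E$ the exceptional divisor of the blow-up. Then $D\sim(n+1)h-E\sim-K_X$. Moreover $D\cong V_1$ and $\OO_D(D)\cong\OO_{V_1}(n+1-d)$.
\begin{enumerate}
\item $d\geq n+2$. The normal bundle of $D$ is not pseudo-effective, so $D$ is exceptional by \ref{ss-mov}. By Theorem \ref{thm-ricci} there is no complete Ricci-flat K\"ahler metric.

\item $d=n+1$. Then $D$ is a fibre of the morphism $X\to\PP^1$ given by the pencil spanned by $V_1$ and $V_2$. Theorem \ref{thm-TY}(2) applies.

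\item $d\leq n$. The ideal of $V_1\cap V_2$ is generated in degrees at most $n+1$, so $|D|$ is base point free. Since $D|_D$ is ample, every irreducible curve $C$ with $D\cdot C=0$ is disjoint from $D$. So $|mD|$ embeds a neighbourhood of $D$ for large $m$. Every $1$-cycle $C$ in $D$ satisfies $D\cdot C=(n+1-d)\,h\cdot C$. A compact curve $C$ in $X\setminus D$ has $D\cdot C=0$ and $h\cdot C>0$, so it is not homologous to such a cycle. Theorem \ref{thm-TY}(1) applies.\qedhere
\end{enumerate}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-chow}]
We use Bishop's theorem \cite{Bis}: a pure-dimensional closed analytic subset of the complement of a divisor has analytic closure if its volume is finite near the divisor. Let $\omega$ be a K\"ahler form on $X$.

The current of integration on a closed hypersurface of $U$ has finite mass by Theorem \ref{thm-main}. So the hypersurface is algebraic, by the theorems of Bishop and Chow.

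Let $f$ be a meromorphic function on $U$ and $\omega_{FS}$ the Fubini--Study form on $\PP^1$. The closed positive current $f^*\omega_{FS}$ has finite mass. The volume of the graph of $f$ in $U\times\PP^1$ is a constant multiple of $\int_U(\omega^n+n\,\omega^{n-1}\wedge f^*\omega_{FS})$, which is finite. So the graph is algebraic and $f$ is rational.

Finally, suppose that $f$ is holomorphic and non-constant. It is rational, so it takes all but finitely many values on $U$. Then the zero set of $\sin f$ is a closed hypersurface with infinitely many components, which contradicts the first part.
\end{proof}

\end{document}
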